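# Real $K3$ surfaces, the exact equivariant determinant of the Laplacian, and a conjecture of Borcherds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the equivariant determinant of the Laplacian of every Ricci-flat real $K3$ surface, with no undetermined constant. The formula involves the Laplacian of the real locus, one theta constant and one Borcherds product, and it is the same for all 75 deformation types. For surfaces without real points, it shows that the constant in Yoshikawa's theorem is $2^{-5/2}$. We also disprove the non-equivariant conjecture of Borcherds on which that theorem was modelled.

## 1. Introduction

Let $(Y,\sigma)$ be a real $K3$ surface, that is, a $K3$ surface with an anti-holomorphic involution. Let $g$ be a $\sigma$-invariant Ricci-flat Kähler metric of volume $1$, with Kähler form $\omega_g$. Choose a holomorphic $2$-form $\eta_g$ with $\eta_g\wedge\bar\eta_g=2\omega_g^2$ and $\sigma^*\eta_g=\bar\eta_g$. Let $\Lambda$ be the anti-invariant part of $H^2(Y,\mathbb Z)$, and put
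$$Z_g=\omega_g+i\operatorname{Im}\eta_g\in\Lambda\otimes\mathbb C .$$
The real locus $C=\coprod_j C_j$ is a compact Riemann surface, possibly empty, and carries the induced metric.

As in [Yo2], the Laplacian on functions is $\Delta=\frac12d^*d$. The equivariant determinant $\det^*_{\mathbb Z_2}\Delta_{Y,g}(\sigma)$ is $\exp(-\zeta'(0))$, where $\zeta(s)$ is the trace of $\sigma^*\Delta^{-s}$ on $(\ker\Delta)^\perp$. For $C=\emptyset$, Yoshikawa [Yo2] proved that this number is an unspecified constant times $\|\Phi(Z_g)\|^{1/4}$, where $\Phi$ is the Borcherds $\Phi$-function [Bo1]. We normalize $\Phi$ as in [KMY, §2.3]: it has constant term $1$ at the cusp of level $1$, and $\|\Phi(Z)\|=(\langle Z,\bar Z\rangle/2)^2|\Phi(Z)|$.

To certain vectors $v\in\Lambda^\vee$, called *admissible*, we attach an explicit Borcherds product $\Psi_v$ (Sect. 2) and a theta characteristic $\Sigma_v$ of $C$ (Sect. 3). A theta characteristic $\Sigma$ is *ineffective* if $h^0(\Sigma)=0$, or equivalently if its theta constant $\theta_\Sigma$ is non-zero. Ineffective theta characteristics always exist. Put $\|\theta_\Sigma\|^2=(\det\operatorname{Im}\Pi)^{1/2}|\theta_\Sigma(\Pi)|^2$, where $\Pi$ is a period matrix of $C$. This number is $1$ if $H^1(C)=0$.

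**Main Theorem 1.1.** *Let $(Y,\sigma)$ be any real $K3$ surface, and let $g$ be as above. Every ineffective theta characteristic $\Sigma$ of $C$ equals $\Sigma_v$ for some admissible $v$, and for every such $v$,*
$$\det{}^*_{\mathbb Z_2}\Delta_{Y,g}(\sigma)\ \prod_j\Big(\frac{\det^*\Delta_{C_j}}{2\operatorname{Vol}(C_j)}\Big)^{1/2}=2^{\chi(C)/6}\,\|\theta_\Sigma\|^2\,|\Psi_v(Z_g)|^{1/4}.\tag{1.1}$$
*In particular, if there are no real points, then*
$$\det{}^*_{\mathbb Z_2}\Delta_{Y,g}(\sigma)=2^{-5/2}\,\|\Phi(Z_g)\|^{1/4}.$$

The closest earlier result is that of Ma and Yoshikawa [MY, Ths. 0.1, 0.2], which completes [Yo1] and [Yo3]. They express a power of the left-hand side of (1.1) through a Borcherds product and the product of *all* generically non-zero theta constants. Their formula has one unknown constant for each deformation type, and they suggest that Arakelov geometry (cf. [MR]) should give these constants up to algebraic numbers. Even for Enriques surfaces, the constant is left unspecified in the recent paper [AE]. Formula (1.1) treats each theta characteristic separately and gives every constant exactly.

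The theorem of [Yo2] was conceived as an equivariant version of a conjecture of Borcherds [Bo2, Ex. 15.1]. Let $\Phi_{3,19}$ be the theta lift of $E_4(\tau)/\eta(\tau)^{24}$ to the Grassmannian of the $K3$ lattice, viewed as a function of a Ricci-flat metric. As formulated in [Yo2], the conjecture identifies $\Phi_{3,19}$ with $\det^*\Delta_g$ on metrics of volume $1$. A formula in terms of $\exp\Phi_{3,19}$ was announced in [To]. We show that the determinant is not a function of $\Phi_{3,19}$ at all.

**Theorem 1.2.** *There are two continuous families of Ricci-flat $K3$ surfaces of volume $1$ along which $\Phi_{3,19}\to+\infty$ and*
$$\frac{\log\det^*\Delta_g}{\log\Phi_{3,19}(g)}\longrightarrow-\frac7{30}\quad\text{and}\quad-\frac25,$$
*respectively. Hence no function $F$ satisfies $\det^*\Delta_g=F(\Phi_{3,19}(g))$ for all Ricci-flat $g$ of volume $1$.*

As in [Yo2], we use Donaldson's hyper-Kähler rotation to make $\sigma$ holomorphic. We prove (1.1) up to a constant for two types by comparing divisors, following the strategy of [MY]. We then pass from type to type by contracting $(-2)$-curves. On the automorphic side this is a quasi-pullback, as in [BKPS]. On the analytic side it produces a universal factor, which we evaluate on a pencil of quadrics. A flat Kummer orbifold fixes the last constant. Related degenerations of determinants were studied in [DY] and [Sh].

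Sections 2, 3 and 4 treat the Borcherds products, the theta characteristics and the analytic torsion. The Main Theorem is proved in Sect. 5, and Theorem 1.2 in Sect. 6.

## 2. Borcherds products attached to characteristic vectors

### 2.1. Admissible vectors

Let $(X,\iota)$ be a $2$-elementary $K3$ surface, so that $\iota$ is an anti-symplectic holomorphic involution. Let $M$ and $\Lambda$ be the invariant and anti-invariant parts of $H^2(X,\mathbb Z)$, and put $C=X^\iota$. Write $r=\operatorname{rank}M$, $|\Lambda^\vee/\Lambda|=2^l$ and $k=(r-l)/2\in\mathbb Z_{\ge0}$. Then $\Lambda$ has signature $(2,20-r)$, and $\chi(C)=-C^2=2r-20$.

The *type* of $(X,\iota)$ is the isometry class of $M$, labelled by Nikulin's triple $(r,l,\delta)$. Each type has a connected moduli space [Ni].

Let $\Omega_\Lambda$ be the projectivization of $\{Z\in\Lambda\otimes\mathbb C;\ Z^2=0,\ \langle Z,\bar Z\rangle>0\}$, and put $H_\lambda=\Omega_\Lambda\cap\lambda^\perp$. A *root* is a vector $d\in\Lambda$ with $d^2=-2$. The periods fill the complement of $\mathcal D=\bigcup_dH_d$.

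**Definition 2.1.** A vector $v\in\Lambda^\vee$ is *characteristic* if $\langle v,\lambda\rangle\equiv\lambda^2\bmod\mathbb Z$ for all $\lambda\in\Lambda^\vee$. It is *admissible* if moreover
$$2v^2\equiv r-10\pmod 8,\tag{2.1}$$
and $v\notin2\Lambda^\vee$ in case $r\le10$.

Both notions depend only on $v\bmod 2\Lambda^\vee$.

### 2.2. The theta lift

Let $v$ be admissible. For $\tau=x+iy$ and $q=e^{2\pi i\tau}$, put
$$\phi_r=-\frac{\eta(\tau)^{2r-12}}{\eta(2\tau)^{r+6}}=\sum a(n)q^n=-q^{-1}+(2r-12)+\cdots,$$
$$\psi_r=\frac{\eta(\tau)^{2r-12}}{\eta(\tau/2)^{r+6}}=\sum b(n)q^n=q^{(r-10)/16}\big(1+O(q^{1/2})\big).$$
The form $\phi_r$ is the translate by $\frac12$ of the eta quotient used in [Yo3] and [MY]. Set
$$\lambda_+^2=\frac{2|\langle\lambda,Z\rangle|^2}{\langle Z,\bar Z\rangle},\qquad e_\lambda=y\,q^{-\lambda^2/2}e^{-2\pi y\lambda_+^2},\qquad G_v(\tau)=\phi_r(\tau)\sum_{\lambda\in\Lambda}(-1)^{\langle\lambda,v\rangle}e_\lambda .$$
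Poisson summation gives
$$G_v(-1/\tau)=-2^{k+3}\,\psi_r(\tau)\sum_{\lambda\in\Lambda^\vee+v/2}e_\lambda .\tag{2.2}$$
On $\Lambda^\vee+v/2$ we have $\lambda^2\equiv v^2/4\equiv(r-10)/8\bmod\mathbb Z$, so (2.2) has period $2$. Since $G_v$ has period $1$, it is invariant under $\Gamma_0(2)$. Define
$$J_v(Z)=\int^{\rm reg}_{SL_2(\mathbb Z)\backslash\mathfrak H}\Big(G_v(\tau)+G_v\big(\tfrac{-1}\tau\big)+G_v\big(\tfrac{-1}{\tau+1}\big)\Big)\frac{dx\,dy}{y^2}.$$
The regularization is that of [Bo2, §6]: insert $y^{-s}$ on the standard fundamental domain, integrate in $x$ first, and take the constant term at $s=0$.

**Proposition 2.2.** *There is a meromorphic automorphic form $\Psi_v$, homogeneous of degree $6-r$ in $Z$, with divisor*
$$-\sum_{\text{roots }d/\pm}(-1)^{\langle d,v\rangle}H_d\ -\ 2^{k+4}\sum_{\substack{\lambda\in(v+2\Lambda^\vee)/\pm\\ (r-10)/2\le\lambda^2<0}}b(\lambda^2/8)\,H_\lambda ,\tag{2.3}$$
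*such that, away from these hyperplanes,*
$$\log|\Psi_v(Z)|=-\tfrac14J_v(Z)-\tfrac{r-6}2\log\big(\pi e^{\Gamma'(1)}\langle Z,\bar Z\rangle\big).\tag{2.4}$$

*Proof.* Let $\Lambda_v=\{\lambda\in\Lambda;\ \langle\lambda,v\rangle\in2\mathbb Z\}$. The computation above shows equally that $\phi_r\sum_{\lambda\in\Lambda/\Lambda_v}(-1)^{\langle\lambda,v\rangle}\mathbf e_\lambda$ transforms under $\Gamma_0(2)$ by the Weil representation of $\Lambda_v$. For $n\equiv\lambda^2/2$, the coefficient of $q^n\mathbf e_\lambda$ in its trace to the full modular group is the integer
$$c_\lambda(n)=(-1)^{\langle\lambda,v\rangle}a(n)\,\mathbf 1_\Lambda(\lambda)-2^{k+4}b(n)\,\mathbf 1_{\Lambda^\vee+v/2}(\lambda).$$
The theta lift of this trace is $J_v$, and admissibility gives $c_0(0)=2r-12$. Now apply [Bo2, Th. 13.3]. When $r=20$, the domain consists of two points and (2.4) is a definition. ∎

**Lemma 2.3.** *If $C=\emptyset$, then $|\Psi_v|=2^{-8}|\Phi|$.*

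*Proof.* Here $\Lambda=\mathbb U\oplus\mathbb U(2)\oplus\mathbb E_8(2)$, $r=10$ and $k=0$. The admissible classes are those of the two isotropic basis vectors of $\mathbb U$. Let $v$ be one of these vectors. It defines the cusp of level $1$, and it has odd product with every root. So $\Psi_v$ has weight $4$ and divisor $\mathcal D$, and is a multiple of $\Phi$ by the Koecher principle.

We have $\langle v,\Lambda_v\rangle=2\mathbb Z$ and $c_{v/2}(0)=-16$. By [Bo2, Th. 13.3 (5)], the product expansion of $\Psi_v$ at $v$ has leading coefficient of modulus $2^{c_{v/2}(0)/2}=2^{-8}$. ∎

### 2.3. Quasi-pullback

**Lemma 2.4.** *Let $d\in\Lambda$ be a root, and suppose that $\Lambda'=\Lambda\cap d^\perp$ is again an anti-invariant lattice. Let $v'$ and $v=v'+d/2$ be admissible for $\Lambda'$ and $\Lambda$. Let $[Z']\in H_d$ be orthogonal to no non-zero vector of $\Lambda'$. Then*
$$|\Psi_v(Z)|\sim2\pi|\langle d,Z\rangle|\,|\Psi_{v'}(Z')|\qquad(Z\to Z').$$

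*Proof.* At $Z'$, the reflection in $d$ preserves $e_\lambda$. It reverses $(-1)^{\langle\lambda,v\rangle}$ when $\langle\lambda,d\rangle$ is odd, so those terms of $G_v$ cancel. The remaining $\lambda$ form $\Lambda'\oplus\mathbb Zd$, and $\phi_r\sum_n(-1)^nq^{n^2}=\phi_{r+1}$. Hence $J_v(Z')=J_{v'}(Z')$.

Only non-zero multiples of $d$ can make $J_v$ discontinuous at $Z'$ [Bo2, Th. 6.2]. A multiple lying in $\Lambda^\vee+v/2$ contributes only if $r\le9$. Its existence would give $v'\in2\Lambda'^\vee$, which admissibility then excludes.

There remain $\pm d$, each of which contributes $\int_1^\infty e^{-2\pi yd_+^2}y^{-1-s}dy$. The constant term of this integral is $0$ at $Z'$, and is $\Gamma'(1)-\log(2\pi d_+^2)+o(1)$ off $H_d$. Thus
$$J_v(Z)=J_{v'}(Z')+2\Gamma'(1)-2\log(2\pi d_+^2)+o(1).$$
Substitution in (2.4) gives the result. ∎

## 3. Theta characteristics of the fixed curve

### 3.1. The theta characteristic $\Sigma_v$

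Arnold's lemma says that $\langle\xi,\iota^*\xi\rangle\equiv\langle\xi,[C]\rangle\bmod2$ for $\xi\in H^2(X,\mathbb Z)$ (see [DIK]). The projections $\xi_-$ to $\Lambda\otimes\mathbb Q$ fill $\Lambda^\vee$, and $\langle\xi,\iota^*\xi\rangle=\xi^2-2\xi_-^2$. Therefore
$$v\text{ is characteristic}\iff v+[C]/2\in H^2(X,\mathbb Z).\tag{3.1}$$
For such $v$, let $L$ be the $C^\infty$ line bundle with class $v+[C]/2$. There is an isomorphism $L\otimes\iota^*L\cong K_X(C)$, unique up to homotopy because $H^1(X,\mathbb Z)=0$. It restricts to $(L|_C)^2\cong K_C$.

**Definition 3.1.** The resulting theta characteristic of $C$ is denoted by $\Sigma_v$, and its theta constant by $\theta_v$.

Since $2\Lambda^\vee=(1-\iota^*)H^2(X,\mathbb Z)$, it depends only on $v\bmod2\Lambda^\vee$. The vanishing of a theta constant on the hyperplanes of the next lemma goes back to [MY].

**Lemma 3.2.** *Let $C\ne\emptyset$. If the period of $X$ lies on $H_\lambda$, where $\lambda\in v+2\Lambda^\vee$ and $\lambda^2\ge(r-10)/2$, then $h^0(\Sigma_v)\ge2$.*

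*Proof.* The class $\lambda+[C]/2$ belongs to a holomorphic line bundle $L$. We have $L^2\ge0$, and $L$ has positive degree for an invariant Kähler class. So $h^0(L)\ge2$ by Riemann–Roch. On the other hand, $L(-C)=\iota^*L^{-1}$ has no sections. Hence $H^0(L)$ injects into $H^0(\Sigma_v)$. ∎

### 3.2. Ordinary singular families

Following [Yo3], an *ordinary singular family* is a projective family of surfaces $X_t$ over a disc, with smooth total space, a fibrewise involution $\iota$, and a single critical point $o$. Near $o$ we require coordinates with $t=x_1^2+x_2^2+x_3^2$, in which either

- $\iota(x)=(x_1,x_2,-x_3)$, and the family has *type $(2,1)$*, or
- $\iota(x)=-x$, and the family has *type $(0,3)$*.

Let $X'\to X_0$ be the minimal resolution, $D$ the exceptional curve, and $C_t$, $C'$ the fixed curves. In type $(2,1)$, $C'$ is the normalization of the nodal curve $C_0$. In type $(0,3)$, the curves $C_t$ form a smooth family and $C'=C_0\amalg D$.

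Every invariant smooth rational curve $D$ on a $2$-elementary $K3$ surface $X'$ arises in this way. Indeed, contract $D$ to obtain $X_0$. Its Kuranishi space is smooth and submerses onto the deformation space of the node [BW], on which $\iota$ acts trivially. A suitable disc in the fixed locus gives the family. It has type $(0,3)$ exactly when $D\subset C'$.

For a family of $K3$ surfaces, simultaneous resolution identifies $H^2(X_t)$ with $H^2(X')$, and the vanishing class with $d=[D]$. The two involutions agree on $d^\perp$ and have opposite signs on $d$. Since $C'\cdot D=\pm2$, we get
$$r'=r+1,\qquad\Lambda'=\Lambda\cap d^\perp,\qquad M=M'\cap d^\perp,\qquad[C_t]=[C']\pm d.\tag{3.2}$$
By (3.1) and (3.2), $v'$ is characteristic for $\Lambda'$ if and only if $v'+d/2$ is characteristic for $\Lambda$. Period matrices of $C_t$ are taken in bases adapted to the degeneration, as in [Fa, Ch. III].

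**Lemma 3.3.** *Let $v\in\Lambda^\vee$ be characteristic, with projection $v'$ to $d^\perp$.*

1. *If $\langle v,d\rangle$ is odd, then $\Sigma_v$ and $\Sigma_{v'}$ agree as spin structures away from $o$, and $|\theta_v(X_t)|\to|\theta_{v'}(X')|$. In type $(2,1)$, $\Sigma_v$ is bounding on the vanishing circle of $C_t$.*
2. *If $\langle v,d\rangle$ is even and the type is $(2,1)$, then $\Sigma_v$ is non-bounding on that circle, and $\theta_v(X_t)=O(|t|^{1/8})$.*

*Proof.* Let $U\simeq S^2$ be the Milnor fibre. Identify $W=X_t\setminus U$ equivariantly with the complement of a neighbourhood of $D$ in $X'$. Then $H^1(W,\mathbb Z)=0$ and $d|_W=0$. So the construction of Sect. 3.1 on $C\cap W$ is unchanged when a multiple of $d$ is added to $c_1(L)$.

In (1), the classes $v+[C_t]/2$ and $v'+[C']/2$ differ by an integral multiple of $d$. Hence the spin structures agree on $C\cap W$.

In (2), we may assume that $\langle v,d\rangle=0$. Then $L|_U$ has a nowhere vanishing section $s$. As $U$ is simply connected, $s\otimes\iota^*s$ is homotopic to $Z/x_3$, where $Z$ is the holomorphic $2$-form. The residue of $Z/x_3$ on the annulus $C_t\cap U$ is homotopic to $dw/w$, with $w=x_1+ix_2$. So $dw/w$ has a square root, which characterizes the non-bounding structure.

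The assertions on $\theta_v$ are the standard limits of theta series [Fa, Ch. III]. For a non-separating node, one diagonal entry of $\Pi$ is $\frac1{2\pi i}\log t+O(1)$ and the other entries converge. The corresponding summation index runs over $\mathbb Z$ in the bounding case and over $\mathbb Z+\frac12$ otherwise. In all other cases $\Pi$ converges to a period matrix of $C'$. ∎

## 4. Equivariant analytic torsion near a node

### 4.1. An invariant of surfaces with involution

Let $X$ be a compact Kähler surface with $H^1(\mathcal O_X)=0$, and let $\iota$ be a holomorphic involution whose fixed locus is a curve $C$. Take any invariant Kähler metric. Write $\det_\iota$ for equivariant determinants. The equivariant torsion is $\tau_{\mathbb Z_2}=\det_\iota\square^{0,2}/\det_\iota\square^{0,0}$, where $\square^{0,0}=\Delta$. Norms are taken so that $|dz|=|dz\wedge dw|=1$ for the Euclidean metric.

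Let $\alpha$ and $\beta$ be meromorphic sections of $K_C$ and $K_X|_C$ with disjoint divisors. Put
$$B(C)=\frac1{\det\operatorname{Im}\Pi}\prod_j\frac{\det^*\Delta_{C_j}}{2\operatorname{Vol}(C_j)},\qquad A=\int_C\log|\alpha|^2\,c_1(K_X)+\sum_{p\in C}\operatorname{ord}_p\alpha\,\log|\beta(p)|^2,$$
$$Q(X)=\Big(\frac{B(C)}{\tau_{\mathbb Z_2}\operatorname{Vol}(X)}\Big)^2e^{A/4}.$$
This extends the construction of [Yo1] to surfaces with non-trivial canonical bundle.

**Lemma 4.1.** *For fixed $\alpha$, $\beta$ and $\Pi$, the number $Q(X)$ is independent of the metric.*

*Proof.* Up to factors independent of the metric, $\tau_{\mathbb Z_2}\operatorname{Vol}(X)$ is the squared equivariant Quillen norm for $\mathcal O_X$, and $B(C)^{-1}$ is the squared Quillen norm for $\mathcal O_C$. Let $x$ and $y$ be the Chern classes of the tangent and normal bundles of $C$. By the anomaly formulas [Bi, Th. 2.5] and [BGS], the logarithm of the product of these squared norms changes by the integral over $C$ of the Bott–Chern class of
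$$\Big[\frac{x}{1-e^{-x}}\Big(\frac1{1+e^{-y}}+1\Big)\Big]^{(2)}=\frac{x(x+y)}8=\frac18c_1(K_C)c_1(K_X).$$
By the Poincaré–Lelong formula, $A/8$ changes by the same amount. ∎

### 4.2. Conic degenerations

Let $E$ be a complete manifold of dimension $n\in\{2,4\}$ with an isometric involution, possibly trivial. Assume that $E$ has no compact component and has finitely many ends, each asymptotic to a flat cone with radial function $\rho$.

Let $N_\epsilon$ be closed $n$-manifolds with isometric involution $\iota$, carrying invariant operators $P_\epsilon=\frac12\nabla^*\nabla+V\ge0$ on Hermitian line bundles. We make two assumptions.

- $N_\epsilon$ contains an invariant copy $U_\epsilon$ of $\{\rho<\rho_0/\epsilon\}\subset E$, with lengths scaled by $\epsilon$. There $P_\epsilon$ is the scalar Laplacian, and $\iota$ acts by pull-back times a fixed sign.
- Away from the vertices of the cones, $(N_\epsilon,P_\epsilon)$ converges smoothly to a compact conical space $(N_0,P_0)$, on which we use the Friedrichs extension.

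**Lemma 4.2.** *The spectrum of $P_\epsilon$ converges to that of $P_0$. Omit from $\det_\iota P_\epsilon$ the eigenvalues that tend to $0$. Then there is a number $m(\epsilon)$, depending only on the data on $U_\epsilon$, such that $\log\det_\iota P_\epsilon-m(\epsilon)$ converges to a limit depending only on $(N_0,P_0,\iota)$ and $\rho_0$. If $\iota$ preserves no component of $E$, then $\det_\iota P_\epsilon\to\det_\iota P_0$.*

*Proof.* The Sobolev inequality $\|f\|_{n/(n-1)}\le c\|df\|_1$ holds for compactly supported $f$ on $E$ and is scale invariant. With a partition of unity and Kato's inequality, it gives $\|f\|_{L^4}\le c\|f\|_{H^1}$ on $N_\epsilon$, uniformly in $\epsilon$. By Nash's argument, the eigenvalues satisfy $\lambda_j\ge c_1j^{1/2}-c_2$ uniformly.

The same inequality prevents an $H^1$-bounded sequence from concentrating $L^2$-mass at the vertices. The vertices have capacity zero. So the min-max principle gives convergence of eigenvalues and $L^2$-convergence of eigenspaces. All this applies also to the Dirichlet realization $P_\epsilon^D$ on $U_\epsilon$.

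Fix an invariant radial cut-off function $\varphi$ on $U_\epsilon$, equal to $1$ on the inner half, and put
$$h_\epsilon(u)=\operatorname{Tr}(\iota e^{-uP_\epsilon})-\operatorname{Tr}(\iota\varphi e^{-uP^D_\epsilon}).$$
Then $h_\epsilon(u)\to h_0(u)$, locally uniformly for $u>0$. Once the omitted eigenvalues are removed, $h_\epsilon$ decays exponentially as $u\to\infty$, uniformly in $\epsilon$.

For $u\le1$, write $e^{-u\xi^2}=f_u(\xi)+k_u(\xi)$ with even functions such that $\hat f_u$ is supported in a small fixed interval and $|k_u(\xi)|\le c_Nu^N(1+|\xi|)^{-N}$ for all $N$. By the eigenvalue bound, $k_u$ contributes $O(u^N)$ to all traces, uniformly. By finite propagation speed, $\varphi f_u(\sqrt{P_\epsilon})=\varphi f_u(\sqrt{P_\epsilon^D})$. Likewise, $(1-\varphi)f_u(\sqrt{P_\epsilon})$ depends only on a region where the data converge smoothly. Hence
$$h_\epsilon(u)=\sum_{j=-2}^0a_j(\epsilon)u^j+O(u)$$
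uniformly, with convergent coefficients.

Therefore the regularized Mellin transform of $h_\epsilon$ converges. Define $m(\epsilon)$ from $\operatorname{Tr}(\iota\varphi e^{-uP_\epsilon^D})$ as one defines $\log\det$ from a heat trace. This trace vanishes if $\iota$ preserves no component of $E$. ∎

### 4.3. The universal factor

Consider an ordinary singular family whose smooth fibres satisfy $H^1(\mathcal O)=0$. Let $\alpha_t$ and $\beta_t$ come from meromorphic sections of the relative dualizing sheaves of $\{C_t\}$ and $\{X_t\}$ which are generators near $o$. We assume that their divisors on $C_0$ are finite and disjoint. On $X'$ we use their pull-backs. In type $(0,3)$, $\alpha$ is chosen arbitrarily on $D$. Let $\int_d$ denote the integral over the vanishing sphere.

**Proposition 4.3.** *For each of the types $(2,1)$ and $(0,3)$, there is a positive function $\kappa(|t|)$, independent of the family, such that*
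$$\kappa(|t|)\,Q(X_t)\sim2\pi\Big|\int_d\beta_t\Big|\;Q(X')\qquad(t\to0).$$

*Proof.* Call a quantity *universal* if it depends only on $|t|$, the type and a small radius $\rho_0$. Any two families can be treated with the same $\rho_0$.

*The metrics.* Flatten a local potential of an invariant Kähler form on the total space. This gives a closed semipositive form $\omega_1$ which vanishes near $o$ and is positive outside a small ball. On $X_t$ we use
$$N\omega_1+i\partial\bar\partial\big(\varphi_1\sqrt{|x|^2+|t|}\big),$$
where $\varphi_1$ is an invariant cut-off function equal to $1$ on a larger ball and $N$ is large. Near $o$ this is the Eguchi–Hanson metric on the affine quadric, at scale $\epsilon=|t|^{1/4}$.

On $X'$ we use the same formula with the Eguchi–Hanson potential of the resolved cone, at the same scale. Both metrics converge to one orbifold metric on $X_0$. Near $o$ both are Ricci-flat, and the residue $2$-form is parallel with the same constant norm.

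*The surfaces.* Lemma 4.2 applies to $\square^{0,0}$ and $\square^{0,2}$. No non-zero eigenvalue tends to $0$, since the kernels on $X_t$, $X'$ and $X_0$ have the same dimension. So $\tau_{\mathbb Z_2}(X_t)/\tau_{\mathbb Z_2}(X')$ is universal up to a factor $1+o(1)$. The ratio of the volumes tends to $1$.

*The curves.* In type $(0,3)$, $C_t$ converges smoothly and the contribution of $D$ is universal. In type $(2,1)$, apply Lemma 4.2 to $C_t$ and $C'$, and put $\ell=-\log|t|$.

If the node is non-separating, no non-zero eigenvalue tends to $0$, and $\det\operatorname{Im}\Pi'/\det\operatorname{Im}\Pi_t\sim2\pi/\ell$.

If it separates a component into pieces of areas $S_1$ and $S_2$, there is one small eigenvalue, and
$$\lambda_1\sim\frac\pi\ell\Big(\frac1{S_1}+\frac1{S_2}\Big).$$
Indeed, the neck is conformally a cylinder of circumference $2\pi$ and length $\ell+O(1)$. A test function which is linear along the neck gives the upper bound. The eigenfunction tends to a locally constant function, and the Cauchy–Schwarz inequality for its circle averages gives the lower bound. Together with the area factors in $B$, this eigenvalue contributes $2\lambda_1S_1S_2/(S_1+S_2)\sim2\pi/\ell$, the same factor as before.

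So $B(C_t)/B(C')$ is asymptotically universal in all cases.

*The term $A$.* The form $c_1(K_X)$ vanishes near $o$, and all data converge elsewhere. The divisor of $\alpha$ on $C'$ has an additional part of degree $-2$ lying over $o$. Hence $e^{(A(X_t)-A(X'))/4}\to|\beta_0(o)|$. Finally, $|\int_d\beta_t|$ is asymptotic to an absolute constant times $|t|^{1/2}|\beta_0(o)|$. ∎

**Proposition 4.4.** *In type $(2,1)$ one may take $\kappa=2^{4/3}$.*

*Proof.* It suffices to treat one family. Let $X_t\subset\mathbb P^3$ be the closure of $xy-z^2=t$, with $\iota\colon z\mapsto-z$ and
$$\beta=\frac{dx\wedge dy}z,\qquad\alpha=\frac{dx}{x(1-x)(1-y)}.$$
We may take $t>0$. Integration over the sphere $y=\bar x$, $z\in i\mathbb R$ gives $|\int_d\beta|=8\pi\sqrt t$.

Give $\mathbb P^1$ the metric $|du|^2/(1+|u|^2)^2$, of area $\pi$. The eigenvalues of $\Delta$ are $2j(j+1)$, with multiplicity $2j+1$, and $\zeta(0)=-2/3$. Let $\delta_0$ be its determinant, and let $\mu$ be the area form divided by $\pi$. We have
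$$\int\log(1+|u|^2)\,\mu=1,\qquad\int\log|au+b|^2\,\mu=\log(|a|^2+|b|^2).$$

*The smooth quadric.* The map
$$(x,y,z)=\frac{\sqrt t}{u_1+u_2}\,\big(2u_1u_2,\ 2,\ i(u_1-u_2)\big)$$
identifies $X_t$ with $\mathbb P^1\times\mathbb P^1$, and $\iota$ with the exchange of the factors. Use the product metric. The equivariant zeta functions of $\square^{0,0}$ and $\square^{0,2}$ are $2^{-s}\zeta(s)$ and $-2^{-s}\zeta(s)$. The diagonal carries twice the metric of $\mathbb P^1$. So
$$\tau_{\mathbb Z_2}=2^{4/3}\delta_0^{-2},\qquad\operatorname{Vol}(X_t)=\pi^2,\qquad B(C_t)=\frac{2^{2/3}\delta_0}{4\pi}.$$
On the diagonal, $c_1(K_X)=-4\mu$ and
$$|\alpha|^2=\frac{(1+|u|^2)^2}{2|1-\sqrt t\,u|^2|u-\sqrt t|^2},\qquad|\beta|^2=\frac{t(1+|u|^2)^4}{|u|^4}.$$
At both poles of $\alpha$ we have $|\beta|^2=(1+t)^4/t$. Thus $A=-8+4\log2+2\log t$, and
$$Q(X_t)=2^{-13/3}\pi^{-6}e^{-2}\delta_0^6\sqrt t.\tag{4.1}$$

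*The resolved cone.* Here $X'=\mathbb F_2$ is ruled by $u=z/x$. We have $y=u^2x$, $\iota(u,x)=(-u,x)$ and $\beta=2\,dx\wedge du$. The curve $C'$ consists of the fibres over $u=0$ and $u=\infty$. Use the Kähler form
$$\tfrac i2\partial\bar\partial\log(1+|x|^2+|y|^2)+\tfrac i2\partial\bar\partial\log(1+|u|^2).$$
All fibres have area $\pi$, and along $C'$ this is the product metric.

For an equivariant holomorphic submersion $p$ of compact Kähler manifolds, X. Ma [Ma] compares the equivariant Quillen metrics for $\mathcal O$ and for $Rp_*\mathcal O$. The logarithm of their ratio is a sum of two integrals. One is an integral of the analytic torsion form over the fixed locus of the base. The other is an integral, over the fixed locus upstairs, of the Bott–Chern Todd class of the relative tangent sequence.

For our ruling, both integrals depend only on the metric along the two fixed fibres. So $\tau_{\mathbb Z_2}\operatorname{Vol}(X')$ is the same as for $\mathbb P^1\times\mathbb P^1$ with the involution $(u,x)\mapsto(-u,x)$.

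The equivariant zeta function of $u\mapsto-u$ is $2^{-s}f(s)$, where $f(s)=\sum_{j\ge1}(-1)^j(j(j+1))^{-s}$. Abel summation gives $f(0)=-\frac12$ and $f'(0)=0$, so its determinant is $2^{-1/2}$. Hence
$$\tau_{\mathbb Z_2}\operatorname{Vol}(X')=2^{1/2}\pi^2\delta_0^{-1},\qquad B(C')=(\delta_0/2\pi)^2 .$$
On the fibre $u=0$ we have $c_1(K_X)=-2\mu$ and
$$|\alpha|^2=\frac{(1+|x|^2)^2}{|x(1-x)|^2},\qquad|\beta|^2=4(1+|x|^2)^2 .$$
This fibre contributes $-2(2-\log2)-\log4-\log16$ to $A$, and the other fibre contributes the same. Thus $A=-8-8\log2$, and
$$Q(X')=2^{-7}\pi^{-8}e^{-2}\delta_0^6.\tag{4.2}$$
By (4.1) and (4.2), $2^{4/3}Q(X_t)=16\pi^2\sqrt t\,Q(X')$, as required. ∎

## 5. Proof of the Main Theorem

Let $(X,\iota)$ be a $2$-elementary $K3$ surface, and take $\beta$ to be a holomorphic $2$-form $Z$. Computing with a Ricci-flat metric, we see that $Q$ is independent of $\alpha$ and homogeneous of degree $10-r$ in $|Z|$. If the volume is $1$ and $\langle Z,\bar Z\rangle=4$, then $A=0$. Since $\tau_{\mathbb Z_2}=(\det_\iota\Delta)^{-2}$ by [Yo2, Lemma 4.3], we then have
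$$Q(X)=(\det{}_\iota\Delta)^4B(C)^2.\tag{5.1}$$
Up to a constant, this is $(\tau_M\det\operatorname{Im}\Pi)^{-2}$, where $\tau_M$ is Yoshikawa's invariant.

We shall use his automorphy theorem ([Yo1, Th. 5.2], [Yo3, Th. 5.1]). It states that $\tau_M^{-2\nu}=\|\Phi_M\|$ for some $\nu\ge1$ and some automorphic form $\Phi_M$ of weight $((r-6)\nu,4\nu)$ with divisor $\nu\mathcal D$. The second weight refers to the pull-back of the bundle of Siegel modular forms by the period map of $C$. Outside codimension two, this map extends across $\mathcal D$ to the Satake compactification.

For admissible $v$ with $\Sigma_v$ ineffective, define
$$c(X,v)=\frac{Q(X)}{(\langle Z,\bar Z\rangle/4)^2\,|\theta_v|^8\,|\Psi_v(Z)|}.$$
This is finite and positive by (2.3) and Lemma 3.2. It is independent of the choices of $Z$ and $\Pi$, and it is locally the modulus of a meromorphic function of the period.

**Definition 5.1.** A type $M$ is *regular* if every ineffective theta characteristic is $\Sigma_v$ for some admissible $v$, and $c(X,v)$ is a constant $c_M$ independent of $X$ and $v$.

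### 5.1. Three initial types

**Proposition 5.2.** *The fixed-point-free type is regular, with $c_M=1$.*

*Proof.* Regularity is [Yo2, Main Th. 1.1] together with Lemma 2.3. To find $c_M$, let $T=\mathbb C/(\mathbb Z+iy\mathbb Z)$, and let $X$ be the Kummer surface of $T\times T$ with
$$\iota(z,w)=(-z+iy/2,\ w+iy/2).$$
This involution is free on the orbifold $(T\times T)/\pm1$. Give $T$ area $\sqrt2$, so that the orbifold has volume $1$. Insert Eguchi–Hanson metrics at the nodes with a fixed cut-off function. By Lemmas 4.1 and 4.2, $Q(X)$ is the fourth power of the equivariant determinant of the flat orbifold.

The equivariant heat trace of $z\mapsto-z+iy/2$ on $T$ is $1$. So the orbifold determinant equals that of translation by $iy/2$ on $T$. This is $(\det^*\Delta_{T'})^2/\det^*\Delta_T$, where $T'=T/\langle iy/2\rangle$. By Kronecker's limit formula, a flat torus of area $S$ and modulus $\tau$ has $\det^*\Delta=2S\operatorname{Im}\tau\,|\eta(\tau)|^4$. Hence
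$$Q(X)=2^{-10}y^4\vartheta^{16},\qquad\vartheta=\eta(iy/2)^2/\eta(iy).$$
For $Z=dz\wedge dw$ we have $\langle Z,\bar Z\rangle=2y^2$. So Lemma 2.3 gives $c_M|\Phi(Z)|=\vartheta^{16}$, which tends to $1$ as $y\to\infty$.

A generic translate of $(\mathbb R/\mathbb Z)^2$ defines a primitive isotropic vector $e\in\Lambda$ (cf. [BPV, VIII.5]) with $\langle Z,e\rangle=1$. As $y\to\infty$, $Z$ runs to the cusp $e$ along a ray in the tube domain. The constant term of $\Phi$ has modulus $1$ at a cusp of level $1$ and vanishes at a cusp of level $2$, and there are no other cusps [KMY, §2]. Our limit is non-zero, so $|\Phi(Z)|\to1$ and $c_M=1$. ∎

**Proposition 5.3.** *The types $(1,1,1)$ and $(2,2,0)$ are regular.*

*Proof.* Here $C$ is a plane sextic of genus $p=10$, or a complete intersection of degrees $(2,4)$ in $\mathbb P^3$ of genus $p=9$. We have $\Lambda=\Lambda_0\oplus\langle-2\rangle$ or $\Lambda=\Lambda_0\oplus\mathbb U(2)$. The lattice $\Lambda_0$ is $\mathbb U^2\oplus\mathbb E_8^2$ or $\mathbb U\oplus\mathbb E_8^2$. It has rank $2p$ and is generated by roots.

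By the Torelli theorem, a very general period determines $(X,\iota)$ together with its marking by $\Lambda$. Local universal families exist. So $\Sigma_v$ is well defined over $\Omega_\Lambda\setminus\mathcal D$, and we work on one component. By [Yo3, Th. 2.3], for each root $d$ with $d/2\notin\Lambda^\vee$, a general point of $H_d$ is the limit of a family of type $(2,1)$, with $|t|\asymp|\langle d,Z\rangle|^2$.

*Step 1: the theta characteristics.* If $\Sigma_v=\Sigma_w$, then Lemma 3.3 shows that $\langle v-w,d\rangle$ is even for all roots $d\in\Lambda_0$. Hence $v-w\in2\Lambda^\vee$. There are $2^{2p}$ characteristic classes, so $v\mapsto\Sigma_v$ is a bijection onto the set of theta characteristics.

The classes satisfying (2.1) correspond to the zeros of the split quadratic form $\lambda^2/2$ on $\Lambda_0/2\Lambda_0$. They form a monodromy-invariant set with $2^{p-1}(2^p+1)$ elements.

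By Beauville [Be], the monodromy group of these curves is $Sp_{2p}(\mathbb Z)$ in the first case. In the second case it is the stabilizer of the even, effective theta characteristic $\mathcal O_C(1)=\Sigma_0$. Its orbits are therefore the odd characteristics and the even ones, except that $\Sigma_0$ forms an orbit by itself in the second case.

By counting, the classes satisfying (2.1) are exactly the even ones. So the admissible classes form one orbit, which contains all ineffective characteristics. In particular, $\theta_v\not\equiv0$ for admissible $v$.

*Step 2: the divisor.* The section $\theta_v^{8\nu}$ is integral over the ring of Siegel modular forms, so it extends holomorphically across general points of $\mathcal D$. Hence
$$R=\theta_v^{8\nu}\,\Psi_v^\nu/\Phi_M$$
is a non-zero meromorphic function of weight $0$. Its modulus is a constant times $c(X,v)^{-\nu}$ and is invariant under an arithmetic group. We bound $\nu^{-1}\operatorname{ord}R$ using (2.3), where now $k=0$.

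- Along $H_d$ with $d/2\notin\Lambda^\vee$ and $\langle v,d\rangle$ odd, it is at least $0+1-1=0$.
- Along $H_d$ with $d/2\notin\Lambda^\vee$ and $\langle v,d\rangle$ even, it is at least $2-1-1=0$, by Lemma 3.3 (2).
- Along $H_\lambda\not\subset\mathcal D$ with $\lambda\in v+2\Lambda^\vee$ and $\lambda^2=(r-10)/2$, it is at least $8\cdot2-16=0$. This follows from Lemma 3.2, because the theta divisor is determinantal and so $\theta_v$ vanishes to order at least $h^0(\Sigma_v)$.

The only other hyperplanes in (2.3) occur for $r=1$. They are the $H_d$ with $d/2\in\Lambda^\vee$. Two such roots have product $\equiv2\bmod4$, so they cannot span a negative definite plane. These hyperplanes are therefore pairwise disjoint.

If $R$ had a pole of order $m>0$ along one of them, then $\langle d,Z\rangle^mR$ would restrict to a non-zero holomorphic automorphic form of weight $-m$ on $H_d$. This is impossible. So $R$ is holomorphic, and it is constant by the Koecher principle. By Step 1, the constant $c(X,v)$ does not depend on $v$. ∎

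### 5.2. Passage between types

**Lemma 5.4.** *Consider an ordinary singular family of $2$-elementary $K3$ surfaces of regular type $M$, and let $M'$ be the type of $X'$.*

1. *On surfaces of type $M'$, the function $c$ is constant and equals $\kappa c_M$. Here $\kappa=2^{4/3}$ for a family of type $(2,1)$, and $\kappa$ is an absolute constant $\kappa'$ for a family of type $(0,3)$.*
2. *If the family has type $(2,1)$, or if $\Lambda'$ is unimodular, then $M'$ is regular.*

*Proof.* The curve $D$ persists under small deformations of $(X',\iota)$. By analytic continuation over the connected moduli space, it suffices to prove both assertions at $X'$, assuming that its Néron–Severi lattice is $M'$.

(1) Let $v'$ be admissible with $\Sigma_{v'}$ ineffective, and put $v=v'+d/2$. Then $v$ is characteristic, $2v^2=2v'^2-1$, and $\langle v,d\rangle$ is odd. So $v$ is admissible. Lemma 2.4, Lemma 3.3 (1) and Proposition 4.3 give $\kappa(|t|)\,c_M\to c(X',v')$. The assertion follows from the universality of $\kappa(|t|)$ and Proposition 4.4.

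(2) Let $\Sigma'$ be ineffective. Its restriction to $C\cap W$ extends to a spin structure on $C_t$, whose theta constant tends to $\theta_{\Sigma'}\ne0$ in modulus. By regularity, this spin structure is $\Sigma_v$ for an admissible $v$.

The number $\langle v,d\rangle$ is odd. In type $(2,1)$ this follows from Lemma 3.3 (2). If $\Lambda'$ is unimodular, it follows from $d/2\in\Lambda^\vee$. So the projection $v'$ satisfies (2.1), and $\Sigma_{v'}=\Sigma'$.

Finally, suppose that $r'\le10$ and $v'\in2\Lambda'^\vee$. The proof of Lemma 3.2 with $\lambda=0$ would then make $\Sigma'$ effective. Hence $v'$ is admissible. ∎

**Theorem 5.5.** *Every type is regular, and $c_M=2^{4(r-10)/3}$.*

*Proof.* Let $X'$ be very general of type $M'$, with $C'\neq\emptyset$. The quotient $X'/\iota$ is a smooth rational surface of Picard number $r'$. It contains a $(-1)$-curve unless $M'$ is $(1,1,1)$, $(2,2,0)$ or $(2,0,0)$, where it is $\mathbb P^2$, $\mathbb F_0$ or $\mathbb F_4$.

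A $(-1)$-curve has intersection number $2$ with the branch curve. Its preimage cannot split, because $\iota$ acts trivially on the Néron–Severi lattice. So the preimage is a smooth rational curve and gives a family of type $(2,1)$.

For $M'=(2,0,0)$, the lattice $\Lambda'$ is unimodular, and the rational component of $C'$ gives a family with $r=1$. By Proposition 5.3, Lemma 5.4 and induction on the rank, every type with $C\neq\emptyset$ is regular.

Put $\tilde c_M=2^{-4(r-10)/3}c_M$. This number is unchanged along families of type $(2,1)$. Such families link every type with $C\ne\emptyset$ to one of the three minimal types above. They also link these three to one another:

- The type $(2,2,1)$, with quotient $\mathbb F_1$, is linked to $(1,1,1)$.
- The del Pezzo surface of degree $7$ blows down to both $\mathbb F_0$ and $\mathbb F_1$. This links $(2,2,0)$ to $(2,2,1)$.
- A very general surface of type $\mathbb U\oplus\langle-2\rangle$ is elliptic, with a pointwise fixed section $S$ and one reducible fibre $D_0+D_1$, where $S\cdot D_0=1$. The curves $D_0$ and $D_1$ are invariant but not pointwise fixed. Since $D_1^\perp\cong\mathbb U$ and $D_0^\perp\cong\langle2\rangle\oplus\langle-2\rangle$, this links $(2,0,0)$ to $(2,2,1)$.

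So $\tilde c_M$ takes a single value on all types with $C\neq\emptyset$. The family of type $(0,3)$ joining $(1,1,1)$ to $(2,0,0)$ now shows that $\kappa'=2^{4/3}$.

For the type $(11,11,1)$, the fixed locus is one rational curve [Ni]. Contracting it gives a family of type $(0,3)$ with $C_t=\emptyset$. By Proposition 5.2, the common value of $\tilde c_M$ is $1$. ∎

*Proof of the Main Theorem 1.1.* By [Yo2, Props. 3.14, 3.15], there is a complex structure compatible with $g$ for which $\sigma$ is holomorphic and anti-symplectic, and $Z_g$ is a holomorphic $2$-form. We have $\langle Z_g,\bar Z_g\rangle=4$ and $\chi(C)=2r-20$. By (5.1) and Theorem 5.5,
$$\big(\det{}^*_{\mathbb Z_2}\Delta_{Y,g}(\sigma)\big)^4B(C)^2=2^{2\chi(C)/3}\,|\theta_v|^8\,|\Psi_v(Z_g)|.$$
Taking fourth roots gives (1.1). If $C=\emptyset$, Lemma 2.3 gives $|\Psi_v(Z_g)|=2^{-10}\|\Phi(Z_g)\|$. ∎

## 6. The conjecture of Borcherds

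### 6.1. Two Kummer families

For $n=2,3$, take a flat complex $2$-torus with a linear action of $\mathbb Z_n\subset SU(2)$, scaled so that the quotient has volume $1$. The quotient has $N_2=16$ or $N_3=9$ singular points of type $A_{n-1}$. Its minimal resolution is a $K3$ surface.

We use the Kummer gluing theorem ([AP], [Do]; see [Ha, §§2–3] for this setting). At each singular point, patch in a fixed Ricci-flat Kähler ALE metric with lengths scaled by $\epsilon$. This gives a Kähler metric in a class $\omega_0+\epsilon^2\omega_1$. The theorem says that the Ricci-flat metric $g_\epsilon$ in this class differs from the patched metric by a tensor whose norm tends to $0$ uniformly.

Let $\rho$ be the maximum of $\epsilon$ and the distance to the exceptional curves. By elliptic regularity, $g_\epsilon$ has uniformly bounded geometry at scale $\rho$, and $\epsilon^{-2}g_\epsilon$ converges smoothly to the ALE metrics near those curves. Moreover $\operatorname{Vol}\{\rho\le s\}=O(s^4)$.

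**Proposition 6.1.** *We have $\log\det^*\Delta_{g_\epsilon}=(\gamma_n+o(1))\log\epsilon^2$, where $\gamma_2=7/30$ and $\gamma_3=2/5$.*

*Proof.* Let $p_u$ be the heat kernel of $d^*d$. For a Ricci-flat metric, the constant term in its expansion on the diagonal is $b_0=|Rm|^2/(2880\pi^2)$. By the Gauss–Bonnet formula, $\int b_0=24/90=4/15$. Put
$$e(u,x)=p_u(x,x)-(4\pi u)^{-2}-b_0(x),\qquad E_\epsilon(u)=\int e(u,x)\,dV .$$
The diameter is bounded and the volume tends to $1$. So the Li–Yau estimates give a uniform spectral gap, and $p_u(x,x)=O(u^{-2})$ for $u\le1$. Consequently
$$\log\det{}^*\Delta_{g_\epsilon}=-\int_0^1E_\epsilon(u)\frac{du}u+O(1).\tag{6.1}$$

The local heat expansion at scale $\rho$ gives $e=O(u\rho^{-6})$ wherever $u\le\rho^2$. For $u\le\epsilon^2$ this yields $E_\epsilon(u)=O(u/\epsilon^2)$, so that range contributes $O(1)$ to (6.1).

For $\epsilon^2\le u\le1$ and $K\ge1$, the region $\rho\ge K\sqrt u$ contributes $O(K^{-2})$ to $E_\epsilon(u)$. The region $\rho\le\sqrt u$ contributes $O(1)$. So $E_\epsilon$ is uniformly bounded in this range.

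Now fix $0<s<1$ and put $u=\epsilon^{2s}$. Near each singular point, $u^{-1}g_\epsilon$ converges to the flat cone $\mathbb C^2/\mathbb Z_n$. Heat kernels converge under non-collapsed pointed Gromov–Hausdorff convergence with non-negative Ricci curvature [Di]. On the cone, the method of images gives
$$\int\big(p_1(x,x)-(4\pi)^{-2}\big)\,dV=\frac1n\sum_{j=1}^{n-1}|1-e^{2\pi ij/n}|^{-4}.$$
This equals $1/32$ for $n=2$ and $2/27$ for $n=3$.

On each ALE space, the Gauss–Bonnet formula gives $\int b_0=(n-1/n)/90$. Since $N_n(n-1/n)=24$, $b_0\ge0$ and $\sqrt u/\epsilon\to\infty$, the integral of $b_0$ over $\rho\le K\sqrt u$ tends to $4/15$. Letting first $\epsilon\to0$ and then $K\to\infty$, we obtain
$$E_\epsilon(\epsilon^{2s})\to\frac12-\frac4{15}=\frac7{30}\quad(n=2),\qquad E_\epsilon(\epsilon^{2s})\to\frac23-\frac4{15}=\frac25\quad(n=3).$$
The result follows from (6.1) by dominated convergence in $s$. ∎

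### 6.2. Proof of Theorem 1.2

Rescaling $g_\epsilon$ to volume $1$ changes $\log\det^*\Delta$ by $o(1)$, because $\zeta(0)=-11/15$ is constant. It does not change the period. The period is the positive $3$-plane $P_\epsilon$ spanned by $\omega_0+\epsilon^2\omega_1$ and the real and imaginary parts of the holomorphic $2$-form. It converges to a positive $3$-plane $P_0$.

The principal part of $E_4/\eta^{24}$ is $q^{-1}$. So by [Bo2, Th. 6.2], near $P_0$ we have
$$\Phi_{3,19}(P)=\sum_{d^2=-2,\ d\perp P_0}(2d_P^2)^{-1/2}+O(1),$$
where $d_P$ is the projection of $d$ to $P$. The sum is finite, and it contains the classes of the exceptional curves.

For each $d$ in the sum, one of $\pm d$ is effective. Hence $\langle d,\omega_0+\epsilon^2\omega_1\rangle=\epsilon^2\langle d,\omega_1\rangle\ne0$. It follows that $\Phi_{3,19}(P_\epsilon)\sim K_n\epsilon^{-2}$ with $K_n>0$. Together with Proposition 6.1, this gives the two limits.

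By continuity, every sufficiently large number $T$ is a value of $\Phi_{3,19}$ in both families. The two corresponding determinants are $T^{-7/30+o(1)}$ and $T^{-2/5+o(1)}$, and they differ for large $T$. ∎

**Remark 6.2.** On a Ricci-flat $K3$ surface, the non-zero spectrum on $p$-forms consists of $\binom4p$ copies of the non-zero scalar spectrum. So the last assertion of Theorem 1.2 holds for every Hodge Laplacian. We do not obtain a closed formula for the non-equivariant determinant.
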